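# Fully Dynamic Treewidth with Polynomial Dependence on the Width and Worst-Case Guarantees

Claude

*Autonomous unpublished manuscript*

## Abstract

Can a tree decomposition of a changing graph be maintained without paying exponentially in its treewidth? Can every single update be fast, even when the adversary watches the algorithm?

For $n$-vertex graphs of treewidth at most $k$, Korhonen, Majewski, Nadara, Pilipczuk, and Sokołowski [FOCS '23] and Korhonen [FOCS '25] maintain decompositions of width $O(k)$. The better of their update times is $2^{O(k)}\log n$ amortized, which gives no speedup over recomputation once $k$ exceeds $\log n$. The expander hierarchy of Goranci, Räcke, Saranurak, and Tan [SODA '21] avoids the exponential factor, but it requires small degrees and loses a factor $n^{o(1)}$ in the width.

We answer both questions positively. With no restriction on degrees, we maintain a binary tree decomposition of width $k^{O(1)}$ in $(k\log n)^{O(1)}$ worst-case update time, with high probability against an adaptive adversary. The same time bound follows for exact distances, vertex-disjoint paths between query sets, and the size of a maximum matching. Our algorithm has two subroutines. The first maintains an elimination order through a lazily rebuilt hierarchy of levels. The second keeps a tree decomposition lazily synchronized with this order. Both adapt ideas that Grilnberger and Skarlatos developed for dynamic $k$-center clustering.

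## 1 Introduction

Treewidth measures how well a graph can be taken apart along small separators [RS86]. It is best known as a tool for NP-hard problems, where an exponential dependence on the width is expected. It is also useful for problems in P. On graphs of treewidth $k$, matchings, vertex flows, and linear systems can be computed in $k^{O(1)}n\log^{O(1)}n$ time [FLS+18]. These algorithms remain efficient for large $k$ because the decomposition can be found equally fast, with width $O(k^2)$ [FLS+18] or $O(k\log n)$ [DY24].

In the *fully dynamic* setting, a graph $G$ on $n$ vertices starts without edges and undergoes edge insertions and deletions. The algorithm is given an integer $2\le k\le n$ and the promise that the treewidth of $G$ never exceeds $k$. We write $\mathrm{poly}(k,\log n)$ for $(k\log n)^{O(1)}$.

**Adaptive adversaries and worst-case bounds.** Our adversary chooses each update after seeing the entire state of the algorithm, including all random bits used so far. We consider sequences of $n^{O(1)}$ updates. *With high probability* means with probability $1-n^{-c}$ for any desired constant $c$. Our time bounds apply to each update separately.

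**Three quantities.** We want to keep the following small at once:

- the *width* of the decomposition;
- the *update time*;
- the *recourse*, which is the number of nodes whose subtree changes in an update. These are the nodes at which a bottom-up dynamic program must be reevaluated.

### 1.1 Related Work

Top trees [AHLT05] solve the problem for forests. Bodlaender [Bod93] handled treewidth two and asked about larger values. Korhonen, Majewski, Nadara, Pilipczuk, and Sokołowski [KMN+23] maintained width $6k+5$ in $2^{k^{O(1)}}n^{o(1)}$ amortized time. Korhonen then made the dependence on $n$ logarithmic.

**Theorem 1.1 ([Kor25]).** *A binary tree decomposition of width at most $9k+8$ can be maintained in $2^{O(k)}\log n$ amortized update time.*

The exponential factor in Theorem 1.1 is built into the structure, which rests on partitioning a set with boundary $b$ into as many as $2^b$ well-linked parts. Dynamic algorithms for the larger parameter treedepth [DKT14, CCD+21] are also at least exponential in their parameter. They group the children of a node by their neighborhoods, and there can be exponentially many groups.

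Goranci, Räcke, Saranurak, and Tan [GRST21] maintain an $n^{o(1)}$-approximate decomposition in $n^{o(1)}$ amortized time, provided that the maximum degree is $n^{o(1)}$. For unrestricted degrees and, say, $k=\log^2 n$, we know of no earlier algorithm that maintains polylogarithmic width in sublinear update time. This leaves the dynamic counterpart of [FLS+18] open:

> Can a tree decomposition of width $k^{O(1)}$ be maintained under edge insertions and deletions in $\mathrm{poly}(k,\log n)$ update time?

### 1.2 Our Contributions

We resolve this question, with worst-case bounds. The algorithm combines two subroutines; the terms in their statements are defined in Section 3. The first subroutine maintains an elimination order, given an oracle for balanced separators.

**Theorem 1.2.** *Given a separator oracle, a randomized fully dynamic algorithm maintains an elimination order of $G$ such that, with high probability:*

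- *The width is $O(k^2\log k)$ and the height is $O(k\sqrt{\log k}\,\log^2 n)$, after every rebuild.*
- *An update makes $\mathrm{poly}(k,\log n)$ oracle calls and rebuilds, each on $\mathrm{poly}(k,\log n)$ vertices, and takes $\mathrm{poly}(k,\log n)$ further time.*

An elimination order describes a tree decomposition only implicitly, and a small change of the order can give a new parent to almost every node. The second subroutine removes this defect.

**Theorem 1.3.** *Suppose an elimination order of an initially edgeless graph undergoes rebuilds, and always has width less than $\omega$ and height at most $d$, where $\omega\le d$. A deterministic algorithm maintains a binary tree decomposition such that:*

- *The width is $O(\omega^2\min\{\omega,\log n\})$ and the depth is $O(d\log n)$.*
- *A rebuild on a set $U$ costs $(|U|\,d\log n)^{O(1)}$ time and recourse in the worst case.*

This decomposition in turn lets us implement the oracle, which yields our main result.

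**Theorem 1.4.** *After $n\cdot\mathrm{poly}(k,\log n)$ preprocessing time, a randomized fully dynamic algorithm maintains a binary tree decomposition of a graph of treewidth at most $k$. With high probability against an adaptive adversary:*

- *The width is $O(\min\{k^6\log^3k,\ k^2\log^6 n\})$ and the depth is $O(k\log^4 n)$.*
- *The worst-case update time and the worst-case recourse are $\mathrm{poly}(k,\log n)$.*

**Corollary 1.5.** *On graphs of treewidth at most $k$, the following are supported with high probability in $\mathrm{poly}(k,\log n)$ worst-case update time:*

1. *Exact distance queries in $\mathrm{poly}(k,\log n)$ time, where edges may be directed and have nonnegative weights.*
2. *Queries for the maximum number of vertex-disjoint paths between two given sets of total size $r$, in $(rk\log n)^{O(1)}$ time.*
3. *The size of a maximum matching. Here the adversary sees the answers but not the random bits.*

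#### 1.2.1 Further Remarks on Our Contributions

**Comparison and limits.** For constant $k$, Theorem 1.1 has smaller width and smaller amortized time. Our gain is an exponential improvement in the dependence on $k$. We have not optimized the exponents. Some loss in width is to be expected, because approximating treewidth within any constant factor is as hard as Small Set Expansion [WAPL14]. Randomness enters Theorem 1.4 only through the static routines in Lemmas 3.4 and 3.5.

**Origin of the ideas.** The lazy levels and the lazy synchronization follow Grilnberger and Skarlatos [GS26], who build on [MP04, BCLP23]. We also use several established techniques:

- Rebuilding only the top of a decomposition is the prefix-rebuilding approach of [KMN+23].
- Balancing size and boundary together follows Reed [Ree92].
- The exchange argument in Lemma 6.2 is of the kind used in [BD02, Kor21].
- Storing sparsifiers along a separator tree goes back to [EGIS96].
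- Our bundles combine geometric group sizes [BS80] with reassignments like those in dynamic edge orientation [BF99].

The new ingredients are the level structure with its accounting (Section 4) and the conversion of an order into a decomposition (Section 5).

### 1.3 Structure of the Paper

Section 2 gives the intuition and Section 3 fixes notation. Sections 4 and 5 prove Theorems 1.2 and 1.3. Section 6 implements the oracle and derives Theorem 1.4 and Corollary 1.5.

## 2 Technical Overview

The clustering algorithm of [GS26] keeps nested point sets of geometrically decreasing sizes, and a new point enters all of them. Two ideas make its guarantees worst-case. First, a level tolerates a number of changes proportional to its size, so it can be rebuilt a little at a time. Second, the output follows the internal solution with a delay, so it changes slowly even when that solution changes abruptly.

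### 2.1 Worst-Case Update Time

We keep nested vertex sets $V=V_0\supseteq V_1\supseteq\dots\supseteq V_L$ with geometrically decreasing size budgets. Each component of $G-V_{i+1}$ has few neighbors and few vertices of $V_i$. An edge update puts a small number of vertices into every set. We then rebuild just enough small pieces of the levels to bring them close to their budgets again. All other rebuilding is postponed.

**The obstacle.** It is tempting to treat the components of lower levels as indivisible when rebuilding a piece. Doing so can inflate separators by a factor at each level, and the losses multiply over $\Theta(\log n)$ levels. Exact well-linkedness prevents this in [Kor25], at exponential cost.

**Our solution.** We always use separators of $G$ itself, and let them cut through the lower levels. Since they are minimum cuts, no lower component gains neighbors. They do use up some budget of the lower levels. However, we only rebuild pieces for which the saving is about $2L$ times the number of separator vertices. The total excess over all budgets therefore decreases.

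### 2.2 Worst-Case Recourse

In the decomposition defined by an elimination order, a subtree hangs below the first vertex of its neighborhood. Reordering a few vertices can move exponentially many subtrees with distinct neighborhoods.

We instead let a subtree stay at an outdated *anchor*, which may be any vertex of its neighborhood. The other neighbors are carried through the tree to the anchor. This costs little width if the neighborhoods anchored at each vertex have a small union. We keep the unions small by correcting one outdated assignment whenever a new one is made.

## 3 Preliminaries

For $X\subseteq V$, let $N(X)$ be the set of vertices outside $X$ with a neighbor in $X$. We identify components with their vertex sets. Dictionaries are balanced search trees, and logarithms are binary.

A *tree decomposition* is a rooted tree with a bag $\chi(t)\subseteq V$ at each node $t$. Every edge lies in some bag, and the nodes containing any given vertex form a nonempty subtree. The *width* is the largest bag size minus one, and the treewidth is the least possible width. The decomposition is *binary* if every node has at most two children.

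A *separation* is a pair $(P,Q)$ with $P\cup Q=V$ such that every edge lies within $P$ or within $Q$. Its *order* is $|P\cap Q|$. It is *$\alpha$-balanced for $Z$* if $|Z\setminus P|$ and $|Z\setminus Q|$ are at most $\alpha|Z|$. A graph of treewidth at most $k$ has a $\frac23$-balanced separation of order at most $k+1$ for every $Z$ [RS86].

A *$(Z_1,Z_2)$-cut* is a vertex set that meets every path from $Z_1$ to $Z_2$. It may contain vertices of $Z_1$ and $Z_2$, and these two sets may overlap. Equivalently, it is $P\cap Q$ for a separation with $Z_1\subseteq P$ and $Z_2\subseteq Q$.

The graph $\mathrm{torso}(G,U)$ has vertex set $U$. Two vertices are adjacent in it if $G$ has a path between them with no inner vertex in $U$. For $S\subseteq U$, the components of $\mathrm{torso}(G,U)-S$ are the nonempty traces on $U$ of the components of $G-S$, and they have the same neighborhoods. In particular, a subset of $U$ is a cut between two subsets of $U$ in the torso exactly when it is one in $G$.

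**Elimination orders.** An *elimination order* is a total order $\prec$ on $V$, represented by a key at each vertex. Let $C(v)$ be the component of $v$ in $G[\{u:u\preceq v\}]$, and put

$$\mathrm{up}(v)=N(C(v)),\qquad B(v)=\mathrm{up}(v)\cup\{v\}.$$

Any two sets $C(\cdot)$ are nested or disjoint. They define the *elimination forest*, in which $v$ is an ancestor of $u$ if $u\in C(v)$. The *width* of the order is $\max_v|\mathrm{up}(v)|$. Its *height* is the largest number of ancestors of a vertex, counting the vertex itself. A tree decomposition can be turned in polynomial time into an order of no larger width; see [Bod98].

**Observation 3.1.** *Every $u\in\mathrm{up}(y)$ is a proper ancestor of $y$, and $u\in\mathrm{up}(z)$ for every $z\ne u$ on the forest path from $y$ to $u$. If $\mathrm{up}(y)\neq\emptyset$, its first vertex $p$ is the parent of $y$, and $\mathrm{up}(y)\subseteq B(p)$.*

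*Proof.* Since $u$ is adjacent to $C(y)$ but not in it, we have $y\prec u$ and $C(y)\subseteq C(u)$. For $z$ as stated, $C(z)$ contains $C(y)$ but not $u$, so $u\in \mathrm{up}(z)$. If $p$ is the parent of $y$, the connected set $C(p)$ contains a neighbor of $C(y)$. That neighbor is a proper ancestor of $y$, so it equals $p$. The last inclusion follows by taking $z=p$. ∎

**Definition 3.2 (cap and rebuild).** A set $U$ is a *cap* if, for every component $C$ of $G-U$, all vertices of $C$ precede all vertices of $N(C)$. A *rebuild on $U$* changes keys in $U$ and possibly inserts or deletes one edge inside $U$. The set $U$ must be a cap both before and after. The rebuild reports the new sets $\mathrm{up}(v)$ for $v\in U$.

**Lemma 3.3.** *Let $U$ be a cap.*

1. *For $y\notin U$, the set $C(y)$ avoids $U$. Every component of $G-U$ is such a set.*
2. *A rebuild on $U$ changes neither $C(y)$ nor $\mathrm{up}(y)$ for $y\notin U$. If it changes the parent of $y$, both parents lie in $U$.*
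3. *For $v\in U$, the set $\mathrm{up}(v)$ is the same in $G$ and in $\mathrm{torso}(G,U)$.*

*Proof.* Let $C$ be the component of $G-U$ containing $y$. All of $N(C)$ comes after $C$. Hence $C(y)\subseteq C$, with equality if $y$ is last in $C$. So $C(y)$ and $\mathrm{up}(y)$ depend only on the order within $C$ and the edges at $C$. The same is true of the parent of $y$, unless $\mathrm{up}(y)\subseteq U$.

For part 3, a component of $G-U$ that is adjacent to a vertex $u\preceq v$ of $U$ lies entirely before $v$. Thus $C(v)$ consists of the corresponding set in the torso together with all components of $G-U$ adjacent to that set. The two sets have the same neighbors. ∎

**Static tools.** We use two published results. Their error probability can be made $n^{-c}$ at the cost of a factor $\log^{O(1)}n$ in time.

**Lemma 3.4 (Feige, Hajiaghayi, and Lee [FHL08]).** *The following can be done in randomized polynomial time for a graph $H$ and $\kappa\ge2$.*

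1. *If $H$ has a $\frac23$-balanced separation of order at most $\kappa$ for a given set $Z$, find a $\frac34$-balanced one of order $O(\kappa\sqrt{\log\kappa})$.*
2. *If $H$ has treewidth at most $\kappa$, find a tree decomposition of width $O(\kappa\sqrt{\log\kappa})$.*

**Lemma 3.5 (Kratsch and Wahlström [KW20]).** *Given a graph $H$ and $Z\subseteq V(H)$, one can find in randomized polynomial time a set $Z'\supseteq Z$ of size $O(|Z|^3)$ that contains a minimum $(Z_1,Z_2)$-cut for all $Z_1,Z_2\subseteq Z$.*

Let $s=\Theta(k\sqrt{\log k})$ be an integer bounding the order in Lemma 3.4(1) for $\kappa=k+1$.

**Definition 3.6 (separator oracle).** Given $Z\subseteq V$, a *separator oracle* returns a set $S$ of at most $s$ vertices such that:

- **(S1)** Every component of $G-S$ contains at most $\frac34|Z|$ vertices of $Z$.
- **(S2)** For every $C\subseteq V\setminus Z$, every component of $G[C\setminus S]$ has at most $|N(C)|$ neighbors in $G$.

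## 4 Fully Dynamic Elimination Order with Worst-Case Update Time

This section proves Theorem 1.2. The parameters are

$$W=8s,\qquad L=\lceil\log(n+1)\rceil,\qquad D=6WL,\qquad d=3(L+1)D.$$

### 4.1 Levels and Clusters

Each vertex has a level $\ell(v)\in\{0,\dots,L\}$. Let $V_i$ be the set of vertices of level at least $i$, and let $G_{\le i}$ be the subgraph induced by the vertices of level at most $i$. The *budget* of level $i$ is $2^{L-i}-1$, and its *excess* is

$$e_i=|V_i|-(2^{L-i}-1).$$

Note that $e_0\le0$ and $e_L=|V_L|$.

A *cluster of level $i$* is a component $X$ of $G_{\le i}$ that contains a vertex of level $i$. Its vertices of level $i$ form $\mathrm{core}(X)$. The cores partition $V$. A cluster $X$ of level $i\geq 1$ is *wasteful* if it contains at most $2|\mathrm{core}(X)|$ vertices of level $i-1$.

We maintain three invariants.

- **(I1)** For every $i$, every component of $G_{\le i}$ has at most $W$ neighbors in $G$.
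- **(I2)** Every core of level less than $L$ has at most $D$ vertices.
- **(I3)** Between edge updates, $e_i<D$ for every $i$.

**The order.** For a cluster $X$, let $H_X=\mathrm{torso}(G[X],\mathrm{core}(X))$. We number the core by an elimination order of $H_X$ obtained from Lemma 3.4(2). The key of a vertex is the triple (level, number, name), and keys are compared lexicographically.

**Stored data.** We store the edges, the keys, the sets $\mathrm{up}(v)$, the sizes $|V_i|$, and the following:

- for each cluster $X$, a record with $\mathrm{core}(X)$ and $N(X)$, to which its core vertices point;
- for each vertex $x$ and level $j$, the list of clusters $X$ of level $j$ with $x\in N(X)$;
- for each level, the list of its wasteful clusters;
- for each pair $u,v$, the number of vertices $y$ with $u,v\in\mathrm{up}(y)$, if it is nonzero.

**Changing levels.** A set $U$ is a *level cap* if, for every component $C$ of $G-U$, all levels in $C$ are strictly smaller than all levels in $N(C)$. Every level cap is a cap. The *closure* $\mathrm{cl}(Z)$ is the union of the cores of all clusters that meet $Z$.

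Levels change only through the procedure $\mathtt{Relevel}(U)$. It assigns prescribed new levels inside a set $U$ that is a level cap both before and after. It may also insert or delete an edge inside $U$. Lemma 4.2 gives its implementation.

### 4.2 Adversarial Edge Updates

**Algorithm 1: $\mathtt{Update}(uv)$**

1. Let $U=\mathrm{cl}(\{u,v\})$. Call $\mathtt{Relevel}(U)$ to give all of $U$ level $L$ and to insert or delete $uv$.
2. While $\max_i e_i\ge D$: choose a level $i$ of maximum excess and a wasteful cluster $X$ of level $i$, and call $\mathtt{Compress}(X)$.

**Algorithm 2: $\mathtt{Compress}(X)$**, for a wasteful cluster $X$ of level $i$

1. Let $A$ be the set of vertices of $X$ of level $i-1$ or $i$. Set $S=\emptyset$.
2. While some component $Y$ of $G[X\setminus S]$ has $|Y\cap A|>D$, *split* $Y$:
   - call the oracle on $Y\cap A$ to get $S_1$, and on $N(Y)$ to get $S_2$;
   - add $(S_1\cup S_2)\cap Y$ to $S$.
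3. Call $\mathtt{Relevel}(\mathrm{cl}(A\cup S))$ to give $S$ level $i$ and $A\setminus S$ level $i-1$. All other levels stay the same.

The set $S$ may contain vertices of any level up to $i$.

### 4.3 Preprocessing Phase

Initially every vertex has level $0$ and forms its own cluster. All three invariants hold.

### 4.4 Analysis of the Algorithm with Worst-Case Update Time

We first implement the level changes. We then check the invariants, bound the number of compressions, and bound the width and height.

#### 4.4.1 Cost of Changing Levels

**Lemma 4.1.** *The set $\mathrm{cl}(Z)$ is a level cap. It can be listed in time polynomial in its size and $\log n$.*

*Proof.* Let $C$ be a component of $G-\mathrm{cl}(Z)$, and let $j$ be its largest level. Suppose that some $x\in N(C)$ has $\ell(x)\le j$. Then $C\cup\{x\}$ lies in one cluster $Y$ of level $j$. The vertex $x$ is in the core of a cluster that meets $Z$, and this cluster is contained in $Y$. Hence $\mathrm{core}(Y)\subseteq \mathrm{cl}(Z)$. This is impossible, because $C$ contains a vertex of $\mathrm{core}(Y)$.

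The clusters containing a vertex form a chain. The successor of $X$ in this chain is the cluster whose core contains a vertex of least level in $N(X)$. Every vertex of $N(X)$ lies in the core of a later cluster of the chain. So following the chains examines only vertices of $\mathrm{cl}(Z)$. ∎

**Lemma 4.2.** *For a level cap $U$, the graph $\mathrm{torso}(G,U)$ can be computed in $(|U|\log n)^{O(1)}$ time. The procedure $\mathtt{Relevel}(U)$ is a rebuild on $U$ and runs within the same bound.*

*Proof.* By Lemma 3.3(1), vertices $u,v\in U$ are adjacent in the torso exactly when $uv$ is an edge or $u,v\in\mathrm{up}(y)$ for some $y\notin U$. We test the latter by subtracting the contributions of all $y\in U$ from the counter of the pair. This also works after an edge inside $U$ has been changed. Let $H$ be the torso of the updated graph.

A cluster with a core vertex outside $U$ lies inside a component of $G-U$. Its record, its numbering, and its wastefulness are unaffected. Every other cluster has its core inside $U$, and we replace the records of these clusters.

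A component of $G-U$ adjacent to a vertex of level at most $i$ has only levels less than $i$. Consequently, for a new cluster $X$ of level $i$ with core in $U$:

- $X\cap U$ is a component of the subgraph of $H$ induced by the levels at most $i$;
- $N(X)$ is the neighborhood of this component in $H$;
- two core vertices are adjacent in $H_X$ exactly when $H$ joins them by a path whose inner vertices have level less than $i$.

This gives the new records and keys. Lemma 3.3(3) gives the new sets $\mathrm{up}(v)$ for $v\in U$. The old and new sets lie in $U$, so the counters and lists can be updated within the bound.

It remains to test each new cluster $X$ for wastefulness. A cluster of level $i-1$ lies in $X$ exactly when it has a neighbor in $\mathrm{core}(X)$. If the level-$(i-1)$ list of some core vertex has more than $2|\mathrm{core}(X)|$ entries, then $X$ is not wasteful. Otherwise we read these lists in full and count the vertices. ∎

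#### 4.4.2 Preservation of the Invariants

**Lemma 4.3.** *Step 1 of $\mathtt{Update}$ is a valid call of $\mathtt{Relevel}$, and it preserves (I1) and (I2).*

*Proof.* The set $U$ is a level cap by Lemma 4.1, and it remains one when its levels are raised. Afterwards each cluster is either an old cluster inside a component of $G-U$, or has level $L$. A cluster of level $L$ is a component of $G$ and has no neighbors. Finally, every component of every $G_{\le i}$ is a cluster of some level. ∎

**Lemma 4.4.** *Let $c=|\mathrm{core}(X)|$. The procedure $\mathtt{Compress}(X)$ performs at most $12c/D$ splits and ends with $|S|\le c/(2L)$.*

*Proof.* Since $X$ is wasteful, $|A|\le3c$. Put a split set $Y$ in class $j\ge0$ if

$$D(4/3)^j<|Y\cap A|\le D(4/3)^{j+1}.$$

By (S1), each component produced by splitting $Y$ has at most $\frac34|Y\cap A|$ vertices of $A$. Hence the sets in one class are not nested, so they are disjoint. The number of splits is at most $\sum_{j\ge 0}(3/4)^j|A|/D\le12c/D$. Each split adds at most $2s=W/4$ vertices, so $|S|\le3Wc/D=c/(2L)$. ∎

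**Lemma 4.5.** *The procedure $\mathtt{Compress}(X)$ makes a valid call of $\mathtt{Relevel}$, and it preserves (I1) and (I2).*

*Proof.* The set $U=\mathrm{cl}(A\cup S)$ is a level cap beforehand. A component of $G-U$ adjacent to $A\cup S$ has levels less than $i$, so it lies in $X$. It avoids $A$, so its levels are at most $i-2$. Therefore $U$ is a level cap afterwards as well.

*Levels $j\ge i$.* The graph $G_{\le j}$ does not change. The only core that changes is that of $X$, which is replaced by the smaller set $S$.

*Level $i-1$.* Components outside $X$ do not change. The new components of $G_{\le i-1}$ inside $X$ are the components of $G[X\setminus S]$. Each has at most $D$ vertices of level $i-1$, by the stopping rule.

We show that they have at most $W$ neighbors throughout Step 2. This is true of $X$ by (I1). Let $Y'$ arise from splitting $Y$. A neighbor of $Y'$ outside $S_1\cup S_2$ belongs to $N(Y)$ and to the component of $G-S_2$ containing $Y'$. By (S1),

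$$|N(Y')|\le 2s+\tfrac34W=W.$$

*Levels $j\le i-2$.* The graph $G_{\le j}$ only loses the vertices of $S$, so (I2) is preserved. We show that every component $C$ of $G_{\le j}-S$ has at most $W$ neighbors throughout Step 2. When $Y$ is split, $C$ is either disjoint from $Y$ and unaffected, or contained in $Y$. In the second case $C$ avoids both query sets $Y\cap A$ and $N(Y)$. Apply (S2) to $S_1$ and $C$, and then to $S_2$ and each component of $G[C\setminus S_1]$. Every resulting component has at most $|N(C)|\le W$ neighbors. ∎

#### 4.4.3 Number of Compressions

**Lemma 4.6.** *If level $i$ has maximum excess and $e_i>0$, then it has a wasteful cluster.*

*Proof.* We have $i\ge1$, since $e_0\le0$. Let $n_j$ be the number of vertices of level $j$. Then

$$n_{i-1}=2^{L-i}+e_{i-1}-e_i\le2^{L-i}.$$

If $i<L$, then $n_i=2^{L-i-1}+e_i-e_{i+1}\ge2^{L-i-1}$. If $i=L$, then $n_i=e_L\ge1$. In both cases $n_i>0$ and $n_{i-1}\le2n_i$. The clusters of level $i$ are disjoint and their cores have total size $n_i$, so one of them is wasteful. ∎

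**Lemma 4.7.** *An update performs at most $L(2L+3)D$ compressions and then satisfies (I3). Throughout the update, $|V_L|\le(2L+3)D$.*

*Proof.* Consider the potential

$$\Phi=\sum_{i=1}^L\max\{0,e_i\}.$$

Before the update, all cores have at most $D$ vertices, by (I2) and (I3). A vertex lies in at most one cluster per level, so $|\mathrm{cl}(\{u,v\})|\le2(L+1)D$. After Step 1, every excess is therefore at most $(2L+3)D$, and $\Phi\le L(2L+3)D$.

Consider a compression at level $i$ of a cluster with core size $c$. We have $c\le e_i$. For $i<L$ this follows from $c\le D\le e_i$, and for $i=L$ from $e_L=|V_L|$.

The compression lowers $e_i$ by $c-|S|$, which leaves it nonnegative. It does not change $e_j$ for $j>i$, and it raises $e_j$ by at most $|S|$ for $j<i$. By Lemma 4.4, the integer $\Phi$ drops by at least

$$c-L|S|\ge c/2>0.$$

This bounds the number of compressions, and none of them increases $|V_L|$. When the loop ends, (I3) holds. ∎

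#### 4.4.4 Width and Height

**Lemma 4.8.** *At all times, $|\mathrm{cl}(\{v\})|\le d$ for every $v$. The order has height at most $d$ and width $O(k^2\log k)$.*

*Proof.* By (I2) and Lemma 4.7, $|\mathrm{cl}(\{v\})|\le LD+(2L+3)D=d$. If $z$ is an ancestor of $v$, then the cluster with $z$ in its core contains $C(z)$ and hence $v$. So all ancestors of $v$ lie in $\mathrm{cl}(\{v\})$.

Now fix a cluster $X$, and contract each component of $G[X]-\mathrm{core}(X)$ to one vertex. The result is a minor of $G$, so it has a tree decomposition with bags of size at most $k+1$. In every bag, replace each contracted vertex by its neighbors in the core. By (I1), there are at most $W$ of them.

The new subtree of a core vertex is its old subtree together with subtrees that intersect it, so it is connected. We obtain a tree decomposition of $H_X$ with bags of size at most $(k+1)W$. The computed order of $H_X$ thus has width $O(kW\sqrt{\log(kW)})=O(k^2\log k)$.

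Let $v\in\mathrm{core}(X)$. The core is a cap of $G[X]$, so by Lemma 3.3(3) this width bounds $|\mathrm{up}(v)\cap X|$. The rest of $\mathrm{up}(v)$ lies in $N(X)$, which has at most $W$ vertices. ∎

#### 4.4.5 Finishing the Proof of Theorem 1.2

Lemma 4.8 gives the width and the height, since $d=O(k\sqrt{\log k}\,\log^2n)$. Lemmas 4.4 and 4.7 bound the number of oracle calls and rebuilds.

In a compression, $|A\cup S|\le4d$, so $|\mathrm{cl}(A\cup S)|\le4d^2$. The set $A$ is found as in the wastefulness test. The sets $Y$ considered in Step 2 are the components of $G-(S\cup N(X))$ that meet $A$. We need only $Y\cap A$, $N(Y)$, and $Y\cap(S_1\cup S_2)$. These can be read from the torsos on $\mathrm{cl}(A\cup S)$ and $\mathrm{cl}(A\cup S\cup S_1\cup S_2)$, both of which contain $N(X)$. The time bound follows from Lemmas 4.1 and 4.2. ∎

## 5 Fully Dynamic Tree Decomposition with Worst-Case Recourse

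This section proves Theorem 1.3. We have $|B(v)|\le\omega$ for every $v$. Parents in the elimination forest are not stored. By Observation 3.1 they can be computed from the sets $\mathrm{up}(\cdot)$ and the keys, so the ancestors of a vertex can be listed in $O(\omega d)$ time.

### 5.1 Lazy Anchors

A *type* is a nonempty set that equals $\mathrm{up}(y)$ for at least one vertex $y$. We keep the types in a dictionary with reference counts. Every type $K$ has an *anchor* $a(K)\in K$, and we put

$$\mathrm{Out}(v)=\bigcup\{K:a(K)=v\}.$$

The types anchored at $v$ are divided into one *open bundle* $\varphi$ and a sequence of nonempty *closed bundles* $\beta_1,\dots,\beta_p$. The size of a bundle is the number of types in it. A closed bundle is discarded when it becomes empty. We maintain two invariants.

- **(A1)** The types in any one bundle cover at most $\omega$ vertices. The types in $\varphi$ are subsets of $B(v)$.
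- **(A2)** For every $j<p$, we have $|\beta_j|\ge|\beta_{j+1}|+\dots+|\beta_p|+|\varphi|$.

**Algorithm 3: Bundle operations**

- $\mathtt{Close}(v)$. If $\varphi$ is nonempty, append it to the sequence of closed bundles. Swap it with its predecessor if that one exists and is smaller. Start a new, empty open bundle.
- $\mathtt{Remove}(K)$. If $K$ is on the *waiting list*, delete it there. Otherwise delete $K$ from its bundle. If this bundle is $\beta_j$ with $j<p$, also move an arbitrary type from $\beta_p$ to the waiting list.
- $\mathtt{Place}(K)$. Let $v$ be the first vertex of $K$, and work with the bundles at $v$.
  1. While $p\ge1$ and all types in $\beta_p$ are subsets of $B(v)$, merge $\beta_p$ into $\varphi$.
  2. Add $K$ to $\varphi$.
  3. If $p\ge1$, take a type $K'\not\subseteq B(v)$ out of $\beta_p$ and call $\mathtt{Place}(K')$.

After a rebuild on $U$, we first call $\mathtt{Close}(v)$ for all $v\in U$. Next we remove all types that have ceased to exist. Finally we place all new and waiting types.

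Each bundle is stored in the leaves of a balanced binary tree that supports insertion, deletion, and concatenation in $O(\log n)$ node changes. Every node records the number and the union of the types below it. The type $K'$ is found by following a vertex outside $B(v)$ down this tree.

### 5.2 The Maintained Decomposition

For a vertex $y$, define

$$\mathrm{ext}(y)=C(y)\cap\bigcup_{w\in\mathrm{up}(y)}\mathrm{Out}(w).$$

These are the vertices of $C(y)$ that are needed by an anchor above $y$. We call $y$ *pinned* if $\mathrm{ext}(y)\ne\emptyset$.

We first define a tree $\mathcal T^\circ$ of unbounded degree. It has a root with an empty bag, a node $t_K$ with bag $K$ for each type $K$, and a node $t_y$ for each vertex $y$, with bag

$$\chi(t_y)=B(y)\cup\mathrm{ext}(y)\cup\mathrm{Out}(y).$$

The parent of $t_K$ is $t_{a(K)}$. The parent of $t_y$ is:

- the root, if $\mathrm{up}(y)=\emptyset$;
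- $t_z$, where $z$ is the forest parent of $y$, if $y$ is pinned;
- $t_K$ with $K=\mathrm{up}(y)$, otherwise.

An edge $uv$ with $u\prec v$ is *stored* at $t_u$.

The binary tree $\mathcal T$ is obtained by inserting nodes between each node and its children.

- Below the root and below each $t_K$, we use a dynamic balanced tree whose inner nodes copy the bag above them.
- Below $t_v$, the type nodes are the leaves of the bundle trees. The bags of the inner nodes are the recorded unions.
- The roots of the bundle trees at $v$ and the nodes of the pinned children of $v$ are joined to $t_v$ by a balanced *connector tree*. Its inner nodes have bag $\chi(t_v)$.

For the edgeless graph, $\mathcal T$ is one balanced tree with leaves $t_y$.

### 5.3 Analysis of the Algorithm with Worst-Case Recourse

#### 5.3.1 Number of Bundles

**Lemma 5.1.** *Invariants (A1) and (A2) hold after every rebuild has been processed. A rebuild on $U$ creates, removes, or reassigns $O(|U|d)$ types.*

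*Proof.* The set $B(v)$ changes only for $v\in U$, and there the open bundle is emptied. Closed bundles never gain types. In $\mathtt{Place}$, we have $K\subseteq B(v)$ by Observation 3.1. This proves (A1).

We check (A2) for each operation.

- $\mathtt{Close}$ leaves both sides of all old inequalities unchanged. The new inequality holds because the last two bundles are sorted by size.
- $\mathtt{Remove}$ never increases a right-hand side. If it decreases a left-hand side by one, it also takes a type out of $\beta_p$, which decreases every right-hand side.
- In $\mathtt{Place}$, merging preserves all inequalities that remain. If a closed bundle is left, Steps 2 and 3 together preserve $|\beta_p|+|\varphi|$.

Discarding empty bundles creates no new inequality.

At most $|U|$ types disappear and at most $|U|$ appear, so we start at most $2|U|$ placements. Consider a recursive call on $K'$ made at $v$. The set $K'$ is a current type that contains $v$ and is not a subset of $B(v)$. By Observation 3.1, its first vertex is a proper descendant of $v$. Hence the recursion has depth at most $d$. ∎

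**Lemma 5.2.** *For every $v$, we have $|\mathrm{Out}(v)|\le q$, where $q=\omega\,(3+\min\{\omega,\log n\})$.*

*Proof.* By (A2), the sum $|\beta_j|+\dots+|\beta_p|$ at least doubles when $j$ decreases by one. Hence $|\beta_1|\ge2^{p-2}$ whenever $p\ge 2$. There are at most $n$ types, and by (A1) a bundle holds at most $2^\omega$ of them. So $p\le2+\min\{\omega,\log n\}$. Each of the $p+1$ bundles covers at most $\omega$ vertices. ∎

#### 5.3.2 Validity of the Decomposition

**Lemma 5.3.** *The tree $\mathcal T$ is a tree decomposition of $G$ of width $O(\omega q)$ and depth $O(d\log n)$.*

*Proof.* In $\mathcal T^\circ$, one or two steps up from $t_y$ lead to the root or to $t_z$ for a proper ancestor $z$ of $y$. Thus $\mathcal T^\circ$ is a tree of depth at most $2d$, and $\mathcal T$ has depth $O(d\log n)$. Bags have size at most $\omega+\omega q$. An edge $uv$ with $u\prec v$ lies in $B(u)$.

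Fix a vertex $x$. Call a node of $\mathcal T^\circ$ *good* if all bags on its path to $t_x$ contain $x$. We must show that every node containing $x$ is good.

Suppose that $x\in\mathrm{Out}(w)$ and $x\ne w$. Then $x$ and $w$ lie in a common type. By Observation 3.1, either $x\in\mathrm{up}(w)$ or $w\in\mathrm{up}(x)$. In the second case, every $z\neq w$ on the forest path from $x$ to $w$ has $w\in\mathrm{up}(z)$ and $x\in C(z)$. So $x\in\mathrm{ext}(z)$, and $z$ is pinned. The forest path is therefore also a path in $\mathcal T^\circ$, and we conclude:

$(\ast)$ If $x\in\mathrm{Out}(w)$ and $x$ is a proper descendant of $w$, then $t_z$ is good for every $z$ on the forest path from $x$ to $w$, including $w$.

We now show that every $t_y$ containing $x$ is good, by induction on the depth of $y$ in the forest. The case $x=y$ is trivial. If $x$ is a proper descendant of $y$, then $x\in\mathrm{ext}(y)\cup\mathrm{Out}(y)$, and $(\ast)$ applies.

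The only remaining case is $x\in\mathrm{up}(y)$. If $y$ is pinned, its forest parent $z$ has $x\in B(z)$, and $t_z$ is good by induction. If $y$ is not pinned, let $K=\mathrm{up}(y)$. Both $t_K$ and $t_{a(K)}$ contain $x$, and $t_{a(K)}$ is good by induction. Either way $t_y$ is good.

A type node $t_K$ containing $x$ is good because $K\subseteq\chi(t_{a(K)})$.

Finally, consider the inserted nodes. The bag of each is a subset of its parent's bag. Moreover, a vertex shared by two adjacent nodes of $\mathcal T^\circ$ lies in all bags inserted between them. Hence $\mathcal T$ is a tree decomposition too. ∎

#### 5.3.3 Finishing the Proof of Theorem 1.3

Lemmas 5.2 and 5.3 give the width and the depth. It remains to bound the cost of a rebuild on $U$.

Take $U$ together with the vertices of all types that were created, removed, or reassigned. Let $U^+$ be the set of their ancestors in the new forest, including these vertices themselves. By Lemma 5.1, $|U^+|=O(|U|\,\omega d^2)$. All bundle operations take place at vertices of $U^+$.

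Let $y\notin U^+$. By Lemma 3.3, $C(y)$ and $\mathrm{up}(y)$ are unchanged. The sets $\mathrm{Out}(\cdot)$ gain or lose only vertices of $U^+$, and $C(y)$ contains no such vertex. Hence $\mathrm{ext}(y)$ is unchanged. So are $\mathrm{Out}(y)$, the bag of $t_y$, and the edges stored there. The parent of $t_y$ in $\mathcal T^\circ$ can change only if $y$ is pinned and its old and new forest parents lie in $U$.

It therefore suffices to do the following for each $v\in U^+$:

1. List the ancestors of each of the at most $\omega q$ vertices in $\bigcup_{w\in B(v)}\mathrm{Out}(w)$. This determines $\mathrm{ext}(v)$. It also determines the pinned children of $v$, because every child $y$ has $\mathrm{up}(y)\subseteq B(v)$. There are at most $\omega q$ of them, as their sets $C(y)$ are disjoint.
2. Recompute the bag of $t_v$, its stored edges, and its connector tree.
3. Delete $t_v$ from, or insert it into, the balanced tree of a type or of the root, as required.

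Together with the bundle operations, this takes $(|U|d\log n)^{O(1)}$ time. A node's subtree changes only if it contains a node that is new or whose bag, edges, or children changed. Listing the ancestors of these nodes costs another factor $O(d\log n)$. ∎

## 6 Fully Dynamic Balanced Separators

We now implement the separator oracle on top of $\mathcal T$.

### 6.1 Maintaining Sparsifiers

A *$Z$-sparsifier* of a graph $H$ is a graph $\mathrm{torso}(H,Z')$, where $Z'\supseteq Z$ contains a minimum $(Z_1,Z_2)$-cut of $H$ for all $Z_1,Z_2\subseteq Z$. Equivalently, it is a torso containing $Z$ in which all these minimum cuts have the same size as in $H$. A minimum cut in the sparsifier is then a minimum cut in $H$. A $Z$-sparsifier of a $Z$-sparsifier is again a $Z$-sparsifier.

**Lemma 6.1.** *Let $H=H_1\cup H_2$ with $V(H_1)\cap V(H_2)\subseteq R\subseteq V(H_1)$. If $H_1'$ is an $R$-sparsifier of $H_1$, then $H_1'\cup H_2$ is a $Z$-sparsifier of $H$ for every $Z\subseteq R\cup V(H_2)$.*

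*Proof.* The discarded vertices have all their edges in $H_1$, so $H_1'\cup H_2$ is a torso of $H$.

Let $Z_1,Z_2\subseteq Z$, and let $(P,Q)$ be a separation of $H$ of minimum order with $Z_1\subseteq P$ and $Z_2\subseteq Q$. The set $P\cap Q\cap V(H_1)$ is an $(R\cap P,R\cap Q)$-cut of $H_1$. Hence $H_1$ has a separation $(P_1,Q_1)$ of order at most $|P\cap Q\cap V(H_1)|$ with $R\cap P\subseteq P_1$, $R\cap Q\subseteq Q_1$, and $P_1\cap Q_1\subseteq V(H_1')$.

Use $(P_1,Q_1)$ on $V(H_1)$ and $(P,Q)$ elsewhere. No vertex of $R\cup V(H_2)$ leaves a side it belonged to. So the result is a separation of $H$ whose sides contain $Z_1$ and $Z_2$. Its order is no larger, and the intersection of its sides lies in $H_1'\cup H_2$. ∎

For a node $t$ of $\mathcal T$, let $G_t$ consist of the vertices in the bags of its subtree and the edges stored there. At $t$ we keep a $\chi(t)$-sparsifier of $G_t$ with $O(|\chi(t)|^3)$ vertices.

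To compute it, take the union of the children's sparsifiers, the bag $\chi(t)$, and the edges stored at $t$. For a child $t'$, the graph $G_{t'}$ meets the rest only in $\chi(t')$. So the union is a $\chi(t)$-sparsifier of $G_t$ by Lemma 6.1. We shrink it by taking the torso on the set given by Lemma 3.5.

### 6.2 Analysis of the Separator Oracle

**Lemma 6.2.** *A separator oracle can be implemented in time polynomial in $|Z|$, $\log n$, and the width and depth of $\mathcal T$.*

*Proof.* Mark the nodes $t_z$ for $z\in Z$ and all their ancestors. Let $H$ be the union of the marked bags, the edges stored at marked nodes, and the sparsifiers of their unmarked children. By Lemma 6.1, $H$ is a $Z$-sparsifier of $G$.

The graph $G$ has a $\frac23$-balanced separation $(P_0,Q_0)$ for $Z$ of order at most $k+1$. A minimum $(Z\cap P_0,Z\cap Q_0)$-cut of $H$ gives such a separation of $H$. So Lemma 3.4(1) finds a $\frac34$-balanced separation of $H$ of order at most $s$. Let $Z_1$ and $Z_2$ be the parts of $Z$ on its two sides.

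We return a minimum $(Z_1,Z_2)$-cut $S$ of $H$, computed by maximum flow. It has at most $s$ vertices, and it is a minimum $(Z_1,Z_2)$-cut of $G$.

*Property (S1).* Every component of $G-S$ avoids $Z_1$ or $Z_2$. Both $Z\setminus Z_1$ and $Z\setminus Z_2$ have at most $\frac34|Z|$ vertices.

*Property (S2).* Write $S=P\cap Q$ for a separation of $G$ with $Z_1\subseteq P$ and $Z_2\subseteq Q$. Let $C\subseteq V\setminus Z$, and let $C'$ be a component of $G[C\setminus S]$. By symmetry, assume $C'\subseteq P\setminus Q$. The pair

$$\bigl(P\cup C\cup N(C),\ Q\setminus C\bigr)$$

is a separation whose sides contain $Z_1$ and $Z_2$. Its order is $|S\setminus C|+|N(C)\setminus P|$. Since $S$ is a minimum cut, $|S\cap C|\le|N(C)\setminus P|$. Every neighbor of $C'$ lies in $S\cap C$ or in $N(C)\cap P$. Therefore $|N(C')|\le|N(C)|$. ∎

### 6.3 Putting Everything Together

**Proof of Theorem 1.4.** Run the algorithm of Theorem 1.2. After each of its rebuilds, update $\mathcal T$ by Theorem 1.3. Then recompute, from the bottom up, the sparsifiers at all nodes whose subtree changed. Oracle calls occur between rebuilds, when $\mathcal T$ and the sparsifiers are current, so Lemma 6.2 answers them. The size bound $s$ of the oracle does not depend on the width of $\mathcal T$, so the parameters are not circular.

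The width of an order is less than its height. We may therefore apply Theorem 1.3 with

$$d=O\bigl(k\sqrt{\log k}\,\log^2n\bigr),\qquad \omega=\min\{O(k^2\log k),\,d\}.$$

The bounds $O(\omega^3)$ and $O(\omega^2\log n)$ give the stated width, and $O(d\log n)$ gives the depth. An update consists of $\mathrm{poly}(k,\log n)$ rebuilds and oracle calls, each of cost $\mathrm{poly}(k,\log n)$. Preprocessing only builds the structures for the edgeless graph.

Every call of Lemma 3.4 or 3.5 uses fresh random bits. It succeeds with probability $1-n^{-c}$ conditioned on the entire history, where $c$ is as large as we wish. There are $n^{O(1)}$ calls, so with high probability all of them succeed. In that event, the arguments above hold for every choice of updates. ∎

**Proof of Corollary 1.5.** For distances, keep at each node $t$ the distances in $G_t$ between the vertices of $\chi(t)$. A path can enter or leave $G_t$ only through $\chi(t)$, so this matrix can replace $G_t$ in any shortest-path computation between vertices of $\chi(t)$ or outside $G_t$. We compute the matrices bottom-up and answer a query by marking nodes as in Lemma 6.2.

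For disjoint paths between $Z_1$ and $Z_2$, build a $(Z_1\cup Z_2)$-sparsifier as in Lemma 6.2 and apply Menger's theorem.

For matchings, give each inserted edge a random value in a prime field of sufficiently large polynomial size. With high probability, the Tutte matrix with these values has rank twice the size of a maximum matching [Lov79].

In the Tutte matrix of $G_t$, call the rows and columns of vertices outside $\chi(t)$ *internal*. They receive no entries from outside $G_t$, so elimination steps that use them are also valid for the whole matrix. While an internal row and an internal column meet in a nonzero entry, pivot on it, delete both, and increment a counter. The remaining internal rows are supported on $\chi(t)$, and we keep only a basis of them. We do the same for the columns.

This leaves a counter and a matrix with at most $2|\chi(t)|$ rows and columns. It is computed by adding up the children's summaries and the edges stored at $t$, and then reducing as above. The root has an empty bag, so its counter is the rank. As long as all answers are correct, the updates coincide with those of an execution that does not depend on the random values. A union bound over that execution completes the proof. ∎
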